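\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\out}{\mathrm{Out}(\mathbb{F})}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thma}{Theorem \ref{main}}
\newtheorem*{thmb}{Corollary \ref{bicombing}}
\newtheorem*{thmc}{Theorem \ref{conj}}

\begin{document}

\title{Bicombings and conjugator length of free-by-cyclic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the mapping torus of every automorphism of a finitely generated free group has an equivariant Lipschitz extension property. In particular it has a synchronous bicombing of linear length. This includes the mapping tori which are neither CAT(0) nor hierarchically hyperbolic. It gives a short proof of the Bridson-Groves quadratic isoperimetric inequality, polynomially growing case included.

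We also answer a question of Bridson-Riley-Sale: the conjugator length function of every free-by-cyclic group is at most linear. Moreover, its conjugacy problem can be solved in polynomial time.
\end{abstract}

\section{Introduction}

Let $\F$ be a free group of finite rank, let $\phi\in\out$, and let $\Gamma$ be the \textit{mapping torus} of $\phi$, so that there is a short exact sequence
$$1\to\F\to\Gamma\to\Z\to 1.$$
A basic problem about these groups is to decide in what sense they are nonpositively curved. When $\phi$ is atoroidal, $\Gamma$ is hyperbolic \cite{BF,Br} and cocompactly cubulated \cite{HW}. For general $\phi$ the usual notions fail. Gersten \cite{Ge} showed that the mapping torus of $a\mapsto a$, $b\mapsto ba$, $c\mapsto ca^2$ is not CAT(0), and many mapping tori are neither hierarchically hyperbolic nor coarse median \cite{MP,BGGH}. Nevertheless Bridson and Groves \cite{BrG} proved, by a long analysis of van Kampen diagrams, that $\Gamma$ always satisfies a quadratic isoperimetric inequality.

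The work of Gautero-Lustig \cite{GL}, Ghosh \cite{Gh} and Dahmani-Li \cite{DL} locates the difficulty: $\Gamma$ is hyperbolic relative to mapping tori of polynomially growing automorphisms. Ghosh used this to deduce the Bridson-Groves theorem from its polynomially growing case. Here we find a form of nonpositive curvature which holds for the polynomially growing pieces, and hence for every $\Gamma$.

\begin{thma}
The mapping torus $\Gamma$ of any $\phi\in\out$ has the Lipschitz extension property. That is, if $\Gamma$ acts freely by isometries on a pseudometric space $Z$, then every equivariant coarsely Lipschitz map from a nonempty invariant subset of $Z$ to $\Gamma$ extends to such a map on $Z$, with the constant multiplied by a factor depending only on $\Gamma$.
\end{thma}

Taking for $Z$ a space of probability measures, we obtain barycenters in $\Gamma$ and therefore a coarsely convex system of paths.

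\begin{thmb}
Every free-by-cyclic group $\Gamma$ has a synchronous bicombing of linear length. More precisely, there are a constant $L$ and an equivariant map $\sigma:\Gamma\times\Gamma\times[0,1]\to\Gamma$ with $\sigma(x,y,0)=x$, $\sigma(x,y,1)=y$ and
$$d\big(\sigma(x,y,t),\sigma(x',y',t')\big)\le L\big((1-t)\,d(x,x')+t\,d(y,y')+|t-t'|\,d(x',y')+1\big).$$
\end{thmb}

Bicombings were available when $\Gamma$ is CAT(0) or hierarchically hyperbolic \cite{HHP}. As far as we know, no synchronous combing was known even for Gersten's group. The Bridson-Groves theorem follows in a few lines (Theorem \ref{quad}), and no part of it is used in our proof. The paths we construct have linear length, but we do not prove that their subpaths are uniform quasi-geodesics. So we leave open whether $\Gamma$ is always semihyperbolic in the sense of Alonso-Bridson \cite{AB}.

The conjugacy problem in $\Gamma$ is solvable \cite{BMMV,BrG}. Bridson, Riley and Sale proved a linear bound on the length of conjugators for one family of polynomially growing automorphisms \cite{BRS1}, and asked whether such a bound holds in all free-by-cyclic groups \cite[Open problem 4.16]{BRS2}. We show that it does.

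\begin{thmc}
For every free-by-cyclic group $\Gamma$ there is a constant $C$ such that any two conjugate elements $u,u'\in\Gamma$ are conjugate by an element of length at most $C(|u|+|u'|)$. The conjugacy problem in $\Gamma$ can be solved in polynomial time.
\end{thmc}

\textbf{Idea of proof: } In Section \ref{exp} we show that the Lipschitz extension property passes from peripheral subgroups to a relatively hyperbolic group. This leaves the polynomially growing case. There $\Gamma$ splits over infinite cyclic subgroups into mapping tori of smaller rank, as in the work of Macura \cite{Mac02} and Hagen \cite{Ha}, and we induct on the rank.

The edge spaces of this splitting are \textit{flow lines}, each parametrized by the height $\Gamma\to\Z$. We first prove that two flow lines are either parallel or diverge at a definite linear rate, however far apart they are (Proposition \ref{div}). This is already enough for Theorem \ref{conj}.

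Next we attach to each edge line two Lipschitz functions on $\Gamma$, by minimizing the distance to a point of the line plus or minus a small multiple of its height. Linear divergence says that the functions of adjacent edges satisfy inequalities of the form $U\ge U'+\text{constant}$ (Lemma \ref{coord}). Inequalities of this form survive McShane's extension of real valued Lipschitz functions \cite{McS}. The extended functions send each point of $Z$ to a vertex space, and tell us how close its image must be to each adjacent edge line. The induction hypothesis then does the rest. The estimates telescope along the Bass-Serre tree, so the constant does not depend on the number of vertex spaces crossed.

\section{Preliminaries}

\begin{description}

\item \textbf{Constants: } Finitely generated groups carry a left invariant word metric $d$, and $|g|=d(1,g)$. We write $A\lesssim B$ if $A\le C(B+1)$, where $C$ depends only on the group and on auxiliary data fixed once for that group. We write $A\asymp B$ if $A\lesssim B$ and $B\lesssim A$. The word \textit{bounded} is used in the same uniform sense.

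\item \textbf{Mapping tori: } By a \textit{mapping torus}, or free-by-cyclic group, we mean a group $\Gamma$ with a nonzero homomorphism $h:\Gamma\to\Z$, the \textit{height}, whose kernel $\F$ is free of finite rank. We allow $h$ not to be onto and $\F$ to be trivial. The \textit{rank} of $\Gamma$ is the rank of $\F$. Note that $\Gamma$ is torsion-free.

A generator of $h(\Gamma)$ determines an element $\phi\in\out$. It is \textit{exponentially growing} if the length of some conjugacy class grows exponentially under iteration, and \textit{polynomially growing} otherwise. In the second case we call $\Gamma$ a \textit{polynomial mapping torus}.

\item \textbf{Extremal functions: } Let $\Delta$ be the set of functions $\xi:\Gamma\to\R$ with $\xi(x)+\xi(y)\ge d(x,y)$ for all $x,y$. Such a function is \textit{extremal} if
$$\xi(x)=\sup_{y}\,\big(d(x,y)-\xi(y)\big)\quad\text{for all }x.$$
We write $\|\cdot\|$ for the supremum norm and use the following facts from \cite[Section 3]{La}. An extremal function $\xi$ is nonnegative and $1$-Lipschitz, and $\|\xi-d(x,\cdot)\|=\xi(x)$. There is a $\Gamma$-equivariant map which sends each $\xi\in\Delta$ to an extremal function $\le\xi$, and which does not increase $\|\cdot\|$-distances.

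\end{description}

\begin{definition}\label{LEP}
A finitely generated group $\Gamma$ has the \emph{Lipschitz extension property} if there is a constant $L$ for which the following holds. Let $\Gamma$ act freely by isometries on a pseudometric space $(Z,\rho)$, let $A\subset Z$ be nonempty and invariant, and let $f:A\to\Gamma$ be an equivariant map with $d(fa,fa')\le\rho(a,a')+1$ for all $a,a'\in A$. Then $f$ extends to an equivariant map $F:Z\to\Gamma$ with $d(Fz,Fz')\le L(\rho(z,z')+1)$ for all $z,z'\in Z$.
\end{definition}

\begin{remark}\label{flex}\upshape
We use the definition with the following freedom.
\begin{enumerate}
\item Suppose that $f$ only satisfies $d(fa,fa')\le K(\rho(a,a')+1)$. Replace $\rho$ by $K(\rho+1)$ on pairs of distinct points. We get an extension with constant $L(K+1)$. In particular the property does not depend on the generating set.
\item It is enough to find $F$ whose restriction to $A$ is at bounded distance from $f$, since we may then redefine $F$ on $A$.
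\item Let $H<\Gamma$ be an undistorted subgroup with the property. Then $gHg^{-1}$-equivariant maps into a bounded neighborhood of a coset $gH$ can be extended, with distances measured in $\Gamma$ and constants independent of $g$. To see this, translate by $g^{-1}$ and compose with an $H$-equivariant closest point projection to $H$.
\end{enumerate}
\end{remark}

\subsection{Relatively hyperbolic groups}

Let $\Gamma$ be hyperbolic relative to a finite collection of finitely generated subgroups. These subgroups are undistorted \cite{DS}. Let $\mathcal P$ consist of their left cosets together with all one-point subsets of $\Gamma$. For $P\in\mathcal P$ let $\pi_P:\Gamma\to P$ be a closest point projection. There are constants $K$ and $\delta$ with the following properties.
\begin{enumerate}
\item[(R1)] If $P\ne P'$ then $\pi_P(P')$ has diameter at most $K$.
\item[(R2)] If $d(\pi_Px,\pi_Py)\ge K$ then $d(x,y)\ge d(x,P)+d(\pi_Px,\pi_Py)+d(y,P)-K$.
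\item[(R3)] Let $q$ be a vertex of a geodesic $[x,y]$. Either there is $P\in\mathcal P$ with $d(x,P)\le d(x,q)-K$ and $d(y,P)\le d(y,q)-K$, or else $q$ lies within $\delta$ of $[x,w]\cup[w,y]$ for every $w\in\Gamma$.
\end{enumerate}
The first two are the standard properties of peripheral projections \cite{Si13}, and they are trivial for one-point sets. The third says that a point of a geodesic is either deep in a peripheral coset or is a transition point, and that triangles are thin at transition points \cite{Si12} (see also \cite[Section 8]{Hr}).

We use the relative hyperbolicity of mapping tori in the following form. It appears in \cite{GL}, for rotationless $\phi$ in \cite{Gh}, and in general in \cite{DL}.

\begin{theorem}\label{relhyp}
The mapping torus of an exponentially growing $\phi\in\out$ is hyperbolic relative to a finite, possibly empty, collection of polynomial mapping tori.
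\end{theorem}

\section{Exponential growth case}\label{exp}

Throughout this section $\Gamma$ is a relatively hyperbolic group, and $\mathcal P$, $K$, $\delta$ are as above. Put $K_1=K+2\delta+1$. We say that an extremal function $\xi$ is \textit{centered} on $P\in\mathcal P$ if
$$\xi(w)\ge d(w,P)-K_1\quad\text{for all }w\in\Gamma.$$

\begin{lemma}\label{center}
Every extremal function is centered on some $P\in\mathcal P$.
\end{lemma}

\begin{proof}
Choose $x,y$ with $\xi(x)+\xi(y)\le d(x,y)+1$. Let $q$ be the vertex of a geodesic $[x,y]$ at distance $\min\{\lfloor\xi(x)\rfloor,d(x,y)\}$ from $x$. Then $d(x,q)\ge\xi(x)-1$ and $d(y,q)\ge\xi(y)-1$. Since $\xi\in\Delta$, every $w$ satisfies
\begin{equation}\label{lower}
\xi(w)\ge d(w,x)-d(x,q)-1,\qquad \xi(w)\ge d(w,y)-d(y,q)-1.
\end{equation}

Suppose that the second alternative of (R3) holds. If $q$ is within $\delta$ of $[x,w]$ then $d(w,q)\le d(w,x)-d(x,q)+2\delta$, and similarly for $y$. By \eqref{lower}, $\xi$ is centered on $\{q\}$.

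Suppose that the first alternative holds for $P$. The numbers $a=d(x,q)-d(x,P)$ and $b=d(y,q)-d(y,P)$ are at least $K$, and $a+b\le d(\pi_Px,\pi_Py)$. Given $w$, we may therefore assume by symmetry that $d(\pi_Pw,\pi_Px)\ge a$. Then (R2) gives $d(w,x)\ge d(w,P)+d(x,q)-K$. By \eqref{lower}, $\xi$ is centered on $P$.
\end{proof}

\begin{lemma}\label{gate}
Let $\xi,\xi'$ be extremal functions centered on distinct $P,P'\in\mathcal P$, and let $p\in\pi_P(P')$. Then $\xi(p)\le\|\xi-\xi'\|+K_1+2K$.
\end{lemma}

\begin{proof}
Let $w\in\Gamma$ and $w'=\pi_{P'}w$, so that $d(\pi_Pw',p)\le K$ by (R1). If $d(\pi_Pw,\pi_Pw')<K$ then $d(w,p)\le d(w,P)+2K$. Otherwise (R2) gives $d(w,P')=d(w,w')\ge d(w,p)-2K$. In both cases
$$d(w,p)\le\max\{\xi(w),\xi'(w)\}+K_1+2K\le\xi(w)+\|\xi-\xi'\|+K_1+2K.$$
Now use $\xi(p)=\sup_w(d(w,p)-\xi(w))$.
\end{proof}

The next statement is an analogue of a theorem of Osajda-Valiunas on coarsely Helly groups \cite{OV}.

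\begin{proposition}\label{relext}
If the peripheral subgroups of $\Gamma$ have the Lipschitz extension property, then so does $\Gamma$.
\end{proposition}

\begin{proof}
Let $Z,A,f$ be as in Definition \ref{LEP}. For $z\in Z$ the function
$$w\mapsto\inf_{a\in A}\big(d(w,fa)+\rho(a,z)+1\big)$$
lies in $\Delta$. Let $\xi_z$ be the extremal function assigned to it. The map $z\mapsto\xi_z$ is equivariant, $\|\xi_z-\xi_{z'}\|\le\rho(z,z')$, and $\xi_a(fa)\le1$ for $a\in A$. Since the action on $Z$ is free, Lemma \ref{center} lets us choose equivariantly a set $P(z)\in\mathcal P$ on which $\xi_z$ is centered. Put $Z_P=\{z:P(z)=P\}$.

Give $Z_P\sqcup P$ the pseudometric pulled back from $\|\cdot\|$ by the maps $z\mapsto\xi_z$ and $p\mapsto d(p,\cdot)$. The stabilizer of $P$ acts freely on this space. By Remark \ref{flex}(3), the identity of $P$ extends to a map $F$, equivariant under this stabilizer, with
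$$d(Fz,Fz')\lesssim\rho(z,z'),\qquad d(Fz,p)\lesssim\xi_z(p)\qquad(z,z'\in Z_P,\ p\in P).$$
If $P$ is a point we take $F$ constant. Do this for one $P$ in each orbit and translate. This defines an equivariant map $F:Z\to\Gamma$.

Let $z\in Z_P$ and $z'\in Z_{P'}$ with $P\ne P'$. Choose $p\in\pi_P(P')$ and $p'\in\pi_{P'}(P)$. By Lemma \ref{gate}, both $\xi_z(p)$ and $\xi_{z'}(p')$ are $\lesssim\rho(z,z')$. Also
$$d(p,p')\le\xi_z(p)+\xi_z(p')\le\xi_z(p)+\xi_{z'}(p')+\rho(z,z').$$
Hence $d(Fz,Fz')\le d(Fz,p)+d(p,p')+d(p',Fz')\lesssim\rho(z,z')$.

Finally let $a\in A\cap Z_P$ and $p=\pi_P(fa)$. Then $d(fa,p)\le\xi_a(fa)+K_1\le K_1+1$, so $\xi_a(p)\le K_1+2$. Thus $d(Fa,fa)$ is bounded, and Remark \ref{flex}(2) finishes the proof.
\end{proof}

\section{Polynomial growth case}\label{poly}

In this section $\Gamma$ is a polynomial mapping torus with height $h$ and $\F=\ker h$.

\subsection{Flow lines and the cyclic splitting}

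The group $\Gamma$ acts on maps $\ell:\R\to\Gamma$ by $(g\ell)(s)=g\cdot\ell(s-h(g))$. A \textit{flow line} is a map $\ell$ which takes finitely many values on bounded intervals and has nontrivial stabilizer. The height is injective on this stabilizer, which is therefore infinite cyclic. For example, if $h(a)>0$ then $s\mapsto a^{\lfloor s/h(a)\rfloor}$ is a flow line fixed by $a$.

A \textit{family} is a union of finitely many $\Gamma$-orbits of flow lines. For $\ell$ in a fixed family, $|h(\ell(s))-s|$ is bounded. Hence
\begin{equation}\label{line}
d(\ell(s),\ell(s'))\lesssim|s-s'|,\qquad|s-h(x)|\lesssim d(x,\ell(s)),\qquad d\big(x,\ell(h(x))\big)\lesssim d(x,\ell).
\end{equation}

The following splitting is well known; see \cite{Mac02,Ha}. We include the proof because we cannot afford to pass to a power of $\phi$.

\begin{lemma}\label{split}
If $\F\ne1$ then $\Gamma$ acts cocompactly and without inversions on a tree $T$ with at least one edge, so that the edge stabilizers are infinite cyclic and meet $\F$ trivially, and the vertex stabilizers are polynomial mapping tori of smaller rank.
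\end{lemma}

\begin{proof}
Represent $\phi$ by a relative train track map on a graph without valence one vertices \cite[Theorem 5.12]{BH}. The map is onto, so the top stratum is not a zero stratum. No stratum is exponentially growing, so the transition matrix of the top stratum is a permutation matrix.

In the universal cover, collapse each component of the preimage of the lower strata to a point. We get an $\F$-tree $T$ with trivial edge stabilizers, whose vertex stabilizers are proper free factors. Each lift of the train track map induces a simplicial map of $T$. This map is bijective on edges, because $\F$ acts freely on the edges and their orbits are permuted. So it is an automorphism, and the action of $\F$ extends to $\Gamma$. Subdivide to remove inversions.

There are finitely many $\F$-orbits of cells, so $h$ is nonzero on the stabilizer of each cell. The monodromy of a vertex stabilizer is the restriction of a power of $\phi$ to a free factor, so it is polynomially growing.
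\end{proof}

\textbf{Notation: } Choose one \textit{standard} vertex in each $\Gamma$-orbit. Let $o$ be one of them and define $\pi:\Gamma\to T$ by $\pi x=xo$. For a standard vertex $v$ put $X_{gv}=g\Gamma_v$, so that $x\in X_{\pi x}$ for all $x$. Choose flow lines $\ell_e$, one for each unoriented edge $e$, with $\ell_{ge}=g\ell_e$. These \textit{edge lines} form a family. By equivariance, $\pi(\ell_e)$ stays within bounded distance of $e$, and $\ell_e$ lies in a bounded neighborhood of $X_v$ for each endpoint $v$ of $e$.

\begin{lemma}\label{sep}
\leavevmode
\begin{enumerate}
\item For each $R$ there is $C$ with the following property. If $d(x,X_v)\le R$, $d(y,X_{v'})\le R$ and $e$ is an edge of $[v,v']$, then every path from $x$ to $y$ in the Cayley graph passes within $C$ of $\ell_e$.
\item The vertex stabilizers are undistorted.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The segment $[v,v']$ is covered by $[v,\pi x]$, $[\pi y,v']$ and the segments $[\pi g,\pi g']$ for consecutive vertices $g,g'$ of the path. So for some vertex $g$ of the path, $g^{-1}e$ lies in a finite set of edges depending only on $R$. This bounds $d(g,\ell_e)=d(1,\ell_{g^{-1}e})$.

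(2) Fix $v$. Put $r(x)=x$ if $\pi x=v$. Otherwise put $r(x)=\ell_e(h(x))$, where $e$ is the first edge of $[v,\pi x]$. The map $r$ is $\Gamma_v$-equivariant, takes values in a bounded neighborhood of $X_v$, and moves the points of $X_v$ a bounded distance.

Let $x,y$ be adjacent in the Cayley graph. If they determine the same edge $e$, then $d(rx,ry)$ is bounded by \eqref{line}. If not, then $r$ moves each of them a bounded distance, by (1) and \eqref{line}. So $r$ turns a geodesic between two points of $X_v$ into a sequence with bounded steps near $X_v$.
\end{proof}

\subsection{Linear divergence of flow lines}

For flow lines $\ell,\ell'$ write $D_{\ell\ell'}(s)=d(\ell(s),\ell'(s))$.

\begin{proposition}[Linear divergence]\label{div}
For every family of flow lines there are $m\ge1$ and $C$ such that any two members $\ell,\ell'$ are of one of the following kinds.
\begin{enumerate}
\item \emph{Parallel:} some element of height $m$ fixes both $\ell$ and $\ell'$.
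\item \emph{Divergent:} $|s-s'|\le C\big(D_{\ell\ell'}(s)+D_{\ell\ell'}(s')+1\big)$ for all $s,s'\in\R$.
\end{enumerate}
\end{proposition}

\begin{proof}
The statement for $m$ implies the statement for its multiples. So we always take $m$ divisible enough that each line $\ell$ under consideration is fixed by an element $a_\ell$ of height $m$. This element is unique, and $\ell,\ell'$ are parallel exactly when $a_\ell=a_{\ell'}$.

We induct on the rank. In rank $0$ all lines are parallel. Otherwise let $T$ be as in Lemma \ref{split}. Call a line of the family \textit{elliptic} if its stabilizer fixes a vertex of $T$, and choose such a vertex equivariantly. Say that a line is \textit{attached} to $v$ if it is an elliptic line with chosen vertex $v$, or the line of an edge at $v$.

The lines attached to $v$ form finitely many $\Gamma_v$-orbits and lie in a bounded neighborhood of $X_v$. For standard $v$, project them equivariantly to $\Gamma_v$ and apply the induction hypothesis and Lemma \ref{sep}(2). We get $m$ and $C$ such that any two lines attached to a common vertex are parallel or divergent. Now let $\ell,\ell'$ be arbitrary members of the family, and put $D=D_{\ell\ell'}$.

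\textbf{Case 1: } Both lines are elliptic, with chosen vertices $v,v'$.

Let $\ell_1,\dots,\ell_n$ be the lines of the edges of $[v,v']$, in order, and put $\ell_0=\ell$ and $\ell_{n+1}=\ell'$. Consecutive lines are attached to a common vertex. If all consecutive pairs are parallel then $a_\ell=a_{\ell'}$.

Otherwise some pair $\ell_i,\ell_{i+1}$ is divergent. By Lemma \ref{sep}(1), a geodesic from $\ell(s)$ to $\ell'(s)$ passes within bounded distance of both $\ell_i$ and $\ell_{i+1}$. Its heights differ from $s$ by $\lesssim D(s)$. So $D_{\ell_i\ell_{i+1}}(s)\lesssim D(s)$ for every $s$, by \eqref{line}. Hence $|s-s'|\lesssim D(s)+D(s')$.

\textbf{Case 2: } At least one of $a_\ell,a_{\ell'}$ acts hyperbolically on $T$.

If $a_\ell$ is hyperbolic, then $\pi\ell(s)$ stays within bounded distance of a constant speed parametrization $\alpha(s)$ of its axis, with $a_\ell\alpha(s)=\alpha(s+m)$. If $a_\ell$ is elliptic, the same holds with $\alpha$ constant. Define $\alpha'$ similarly for $\ell'$. The speeds $\lambda,\lambda'$ of $\alpha,\alpha'$ lie in a finite set determined by the family. The function $D_T(s)=d_T(\alpha(s),\alpha'(s))$ satisfies $D_T(s)\lesssim D(s)$.

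If $\lambda\ne\lambda'$, the triangle inequality gives $|\lambda-\lambda'|\,|s-s'|\le D_T(s)+D_T(s')$, so the lines are divergent.

Suppose that $\lambda=\lambda'>0$. If $\lambda|s-s'|\le D_T(s)+D_T(s')+\lambda m+2$ for all $s,s'$, the lines are again divergent. If this fails for some $s<s'$, then the segments $\alpha[s,s']$ and $\alpha'[s,s']$ share a subsegment of length greater than $\lambda m+2$, and traverse it in the same direction. Both $a_\ell$ and $a_{\ell'}$ translate along it by $\lambda m$, so $a_\ell^{-1}a_{\ell'}$ fixes an edge. This element lies in $\F$, so it is trivial and the lines are parallel.
\end{proof}

For two lines $\ell,\ell'$ of a family, let $w$ be the minimum of the integer valued function $D_{\ell\ell'}$, and let $c$ be a point where it is attained. Call a pair of signs $(\eps,\eps')$ \textit{admissible} if $\eps=\eps'$ or the lines are divergent. Put
$$N(s,s')=w+\max_{(\eps,\eps')\text{ admissible}}\big(\eps'(s'-c)-\eps(s-c)\big).$$
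Thus $N(s,s')=w+|s-s'|$ for parallel lines, and $N(s,s')=w+|s-c|+|s'-c|$ for divergent lines.

\begin{corollary}\label{formula}
Uniformly over the pairs of lines in a family, $d(\ell(s),\ell'(s'))\asymp N(s,s')$.
\end{corollary}

\begin{proof}
Put $D=D_{\ell\ell'}$. By \eqref{line} we have $d(\ell(s),\ell'(s'))\asymp D(s)+|s-s'|$ and $|D(s)-D(s')|\lesssim|s-s'|$. For parallel lines $D$ has period $m$, so $D(s)\asymp w$. For divergent lines $|s-c|\lesssim D(s)+D(c)\le2D(s)$, so $D(s)\asymp w+|s-c|$.
\end{proof}

\subsection{Coordinates along an edge line}

By Corollary \ref{formula} and \eqref{line}, we can fix $\kappa>0$ so small that all edge lines $\ell,\ell'$ satisfy
\begin{equation}\label{kappa}
\kappa N(s,s')\le d(\ell(s),\ell'(s'))+1,\qquad\kappa|s-h(x)|\le\tfrac12\big(d(x,\ell(s))+1\big).
\end{equation}
Let $M\ge2$ be a constant, to be fixed below. For an edge $e$ with midpoint $m_e$, a sign $\eps$ and $x\in\Gamma$, put
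$$B_e^\eps(x)=\inf_{s\in\R}\big(d(x,\ell_e(s))+\eps\kappa s\big)+M\,d_T(\pi x,m_e).$$
We have $\frac12\le d_T(\pi x,m_e)\lesssim d(x,\ell_e)$. So the second inequality in \eqref{kappa} gives
\begin{equation}\label{size}
\tfrac12\big(d(x,\ell_e)+1\big)\le B_e^\eps(x)-\eps\kappa h(x)\lesssim d(x,\ell_e).
\end{equation}

From now on edges are oriented, and $\bar e$ is the reverse of $e$. Say that $x$ is \textit{ahead of} $e$ if $e$ points towards $\pi x$, and \textit{behind} $e$ otherwise. Define
$$U_e^\eps(x)=\begin{cases}B_e^\eps(x)&\text{if $x$ is ahead of $e$,}\\-B_e^{-\eps}(x)&\text{if $x$ is behind $e$.}\end{cases}$$
A pair $(e,e')$ is \textit{consecutive} if $e'$ starts where $e$ ends and $e'\ne\bar e$.

\begin{lemma}\label{coord}
For $M$ large enough the following hold.
\begin{enumerate}
\item $U_{\bar e}^\eps=-U_e^{-\eps}$ and $U_{ge}^\eps(gx)=U_e^\eps(x)+\eps\kappa h(g)$.
\item $|U_e^\eps(x)-U_e^\eps(y)|\lesssim d(x,y)$.
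\item Let $(e,e')$ be consecutive. Let $w,c$ be the numbers associated to $\ell_e,\ell_{e'}$, and let $(\eps,\eps')$ be admissible for these lines. Then, on all of $\Gamma$,
$$U_e^\eps-\eps\kappa c\ \ge\ U_{e'}^{\eps'}-\eps'\kappa c+\kappa w+1.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is immediate from the definitions.

\textit{Proof of (2): } The functions $B_e^\eps$ are uniformly Lipschitz. This settles the case where $x,y$ are on the same side of $e$. If they are on opposite sides, then $d(x,\ell_e)+d(y,\ell_e)\lesssim d(x,y)$ by Lemma \ref{sep}(1). By \eqref{size} we have $|U_e^\eps-\eps\kappa h|\lesssim d(\cdot,\ell_e)$ on both sides of $e$, and the claim follows.

\textit{Proof of (3): } By the first inequality in \eqref{kappa}, for all $s,s'$ we have
\begin{equation}\label{tilt}
d(\ell_e(s),\ell_{e'}(s'))+\eps\kappa(s-c)-\eps'\kappa(s'-c)\ge\kappa w-1.
\end{equation}
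There are three possible positions for a point $x$.

Suppose that $x$ is ahead of both edges. By Lemma \ref{sep}(1), a geodesic from $x$ to $\ell_e(s)$ passes within a uniform distance $C$ of some point $\ell_{e'}(s')$. With \eqref{tilt} this gives
$$d(x,\ell_e(s))+\eps\kappa(s-c)\ge d(x,\ell_{e'}(s'))+\eps'\kappa(s'-c)+\kappa w-2C-1.$$
Also $d_T(\pi x,m_e)=d_T(\pi x,m_{e'})+1$. Taking the infimum over $s$ proves the claim, provided that $M\ge2C+2$.

Suppose that $x$ is behind both edges. Apply the previous case to the consecutive pair $(\bar e',\bar e)$ and the signs $(-\eps',-\eps)$, and use (1).

Suppose that $x$ is ahead of $e$ and behind $e'$. We must show that
$$\big(B_e^\eps(x)-\eps\kappa c\big)+\big(B_{e'}^{-\eps'}(x)+\eps'\kappa c\big)\ge\kappa w+1.$$
By the triangle inequality and \eqref{tilt}, the left side is at least $\kappa w-1+M$.
\end{proof}

\subsection{The extension}

\begin{proposition}\label{polyext}
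Every polynomial mapping torus has the Lipschitz extension property.
\end{proposition}

\begin{proof}
Let $Z,A,f$ be as in Definition \ref{LEP}. No constant below depends on them.

Fix $\Lambda>0$ and consider the functions $\psi:\Gamma\to\R$ with $|\psi(x)-\psi(y)|\le\Lambda(d(x,y)+1)$. Following McShane, put
$$\widehat\psi(z)=\frac12\Big(\inf_{a\in A}\big(\psi(fa)+\Lambda\rho(z,a)\big)+\sup_{a\in A}\big(\psi(fa)-\Lambda\rho(z,a)\big)\Big).$$
This is a $\Lambda$-Lipschitz function on $Z$, and it differs from $\psi\circ f$ by at most $2\Lambda$ on $A$. The operation $\psi\mapsto\widehat\psi$ preserves inequalities. It commutes with adding a constant, with changing the sign, and with the action of $\Gamma$.

We induct on the rank. In rank $0$, identify $\Gamma$ with $\Z$, let $\psi$ be the inclusion in $\R$, and take $F=\lfloor\widehat\psi\rfloor$. Now assume that $\F\ne1$.

\textbf{Step 1: Coordinates on $Z$. } Choose one $\Lambda$ for all the functions $U_e^\eps$, using Lemma \ref{coord}(2). The extended functions $\widehat U_e^\eps$ satisfy items (1) and (3) of that lemma on all of $Z$. For $z\in Z$ define real numbers $\tau_e(z),S_e(z)$ and a point $p_e(z)\in\Gamma$ by
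$$\widehat U_e^\pm(z)=\tau_e(z)\pm\kappa S_e(z),\qquad p_e(z)=\ell_e(S_e(z)).$$
One should think of $\tau_e(z)$ as a signed distance from $z$ to $\ell_e$, and of $p_e(z)$ as a projection to $\ell_e$. We have
$$\tau_{\bar e}=-\tau_e,\qquad p_{\bar e}=p_e,\qquad\tau_{ge}(gz)=\tau_e(z),\qquad p_{ge}(gz)=g\,p_e(z),$$
and
\begin{equation}\label{lip}
|\tau_e(z)-\tau_e(z')|+d(p_e(z),p_e(z'))\lesssim\rho(z,z').
\end{equation}

Let $(e,e')$ be consecutive. Maximizing over the admissible signs in Lemma \ref{coord}(3) gives $\tau_e-\tau_{e'}\ge1+\kappa N(S_e,S_{e'})$. By Corollary \ref{formula} there is a uniform $C$ with
\begin{equation}\label{key}
\tau_e(z)-\tau_{e'}(z)\ge1,\qquad d(p_e(z),p_{e'}(z))\le C\big(\tau_e(z)-\tau_{e'}(z)\big).
\end{equation}
Note that the second inequality has no additive error.

For $a\in A$, the numbers $\widehat U_e^\pm(a)$ are within $2\Lambda$ of $U_e^\pm(fa)$. So \eqref{size} gives $d(fa,\ell_e)\lesssim|\tau_e(a)|$ and $|S_e(a)-h(fa)|\lesssim d(fa,\ell_e)$. With \eqref{line} we obtain
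\begin{equation}\label{onA}
d(fa,p_e(a))\lesssim|\tau_e(a)|.
\end{equation}

\textbf{Step 2: Choosing a vertex. } For each $z\in Z$ there is a vertex $v$ such that $\tau_e(z)\le0$ for all edges $e$ leaving $v$. To find one, start anywhere and keep crossing edges with $\tau_e(z)>0$. The walk does not backtrack, since $\tau_{\bar e}=-\tau_e$. By \eqref{key} the value of $\tau$ drops by at least $1$ at each step, so the walk stops. As the action on $Z$ is free, we can choose such a vertex $v(z)$ equivariantly. Put $Z_v=\{z:v(z)=v\}$.

If $a\in A\cap Z_v$, then $fa$ is within bounded distance of $X_v$. This is clear if $\pi(fa)=v$. Otherwise $fa$ is ahead of an edge $e$ leaving $v$. Then \eqref{size} gives $\frac12d(fa,\ell_e)\le\tau_e(a)+2\Lambda\le2\Lambda$, and $\ell_e$ lies near $X_v$.

\textbf{Step 3: Extending over $Z_v$. } Suppose that $Z_v\ne\emptyset$. Enlarge it to a pseudometric space $Y_v$ by adding one point $(z,e)$ for each $z\in Z_v$ and each edge $e$ leaving $v$. We regard $(z,e)$ as the tip of a segment of length $|\tau_e(z)|$ attached at $z$. So its distance to $z'\in Z_v$ is $|\tau_e(z)|+\rho(z,z')$, and its distance to a different tip $(z',e')$ is $|\tau_e(z)|+\rho(z,z')+|\tau_{e'}(z')|$. The group $\Gamma_v$ acts freely by isometries on $Y_v$.

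Send each tip $(z,e)$ to $p_e(z)$, and each $a\in A\cap Z_v$ to $fa$. This map is $\Gamma_v$-equivariant and takes values in a bounded neighborhood of $X_v$. We check that it is coarsely Lipschitz. If $e\ne e'$ both leave $v$, then $(\bar e,e')$ is consecutive, and \eqref{key} gives
$$d(p_e(z),p_{e'}(z))\le C\big(|\tau_e(z)|+|\tau_{e'}(z)|\big).$$
This holds trivially for $e=e'$ as well. Combining it with \eqref{lip} and \eqref{onA}, we get
\begin{align*}
d(p_e(z),p_{e'}(z'))&\lesssim|\tau_e(z)|+\rho(z,z')+|\tau_{e'}(z')|,\\
d(p_e(z),fa)&\lesssim|\tau_e(z)|+\rho(z,a).
\end{align*}
For two points of $A\cap Z_v$ the required bound is the hypothesis on $f$.

The group $\Gamma_v$ is undistorted and has the Lipschitz extension property by induction. So by Remark \ref{flex} our map extends over $Y_v$. On $Z_v$ this gives a $\Gamma_v$-equivariant map $F$ which agrees with $f$ on $A\cap Z_v$ and satisfies
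\begin{equation}\label{local}
d(Fz,Fz')\lesssim\rho(z,z'),\qquad d(Fz,p_e(z))\lesssim|\tau_e(z)|
\end{equation}
for all $z,z'\in Z_v$ and all $e$ leaving $v$. Do this for the standard vertices and translate. We obtain an equivariant extension $F:Z\to\Gamma$ of $f$.

\textbf{Step 4: Comparing different vertices. } Let $z\in Z_v$ and $z'\in Z_{v'}$ with $v\ne v'$, and let $e_1,\dots,e_n$ be the edge path from $v$ to $v'$. By Step 2 we have $\tau_{e_1}(z)\le0\le\tau_{e_n}(z')$. Summing \eqref{key} along the path gives
$$d(p_{e_1}(z),p_{e_n}(z))\le C\big(\tau_{e_1}(z)-\tau_{e_n}(z)\big).$$
Together with \eqref{local}, this shows that
$$d(Fz,p_{e_n}(z))\lesssim-\tau_{e_n}(z),\qquad d(Fz',p_{e_n}(z'))\lesssim\tau_{e_n}(z').$$
Therefore, by \eqref{lip},
$$d(Fz,Fz')\lesssim\tau_{e_n}(z')-\tau_{e_n}(z)+d(p_{e_n}(z),p_{e_n}(z'))\lesssim\rho(z,z').$$
This completes the induction.
\end{proof}

\begin{theorem}\label{main}
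The mapping torus of any $\phi\in\out$ has the Lipschitz extension property.
\end{theorem}

\begin{proof}
For polynomially growing $\phi$ this is Proposition \ref{polyext}. For exponentially growing $\phi$, combine that proposition with Theorem \ref{relhyp} and Proposition \ref{relext}.
\end{proof}

\section{Applications}

\subsection{Bicombings}

A \textit{synchronous bicombing} of $\Gamma$ is an equivariant choice, for all $x,y\in\Gamma$, of a sequence $c_{xy}(0),c_{xy}(1),\dots$ with bounded steps, which starts at $x$ and is eventually equal to $y$, such that
$$d(c_{xy}(k),c_{x'y'}(k))\lesssim d(x,x')+d(y,y')\quad\text{for all }k.$$
It has \textit{linear length} if $c_{xy}$ is constant after $\lesssim d(x,y)$ steps.

\begin{corollary}\label{bicombing}
Every free-by-cyclic group $\Gamma$ has a synchronous bicombing of linear length. More precisely, there are a constant $L$ and an equivariant map $\sigma:\Gamma\times\Gamma\times[0,1]\to\Gamma$ with $\sigma(x,y,0)=x$, $\sigma(x,y,1)=y$ and
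$$d\big(\sigma(x,y,t),\sigma(x',y',t')\big)\le L\big((1-t)\,d(x,x')+t\,d(y,y')+|t-t'|\,d(x',y')+1\big).$$
\end{corollary}

\begin{proof}
Let $Z$ be the set of finitely supported probability measures on $\Gamma$, with the pseudometric
$$\rho(\mu,\nu)=\sup_{w\in\Gamma}\Big|\int d(w,\cdot)\,d\mu-\int d(w,\cdot)\,d\nu\Big|.$$
The action on $Z$ is free because $\Gamma$ is torsion-free. The Dirac masses $\delta_x$ form an isometric copy of $\Gamma$. By Theorem \ref{main}, the map $\delta_x\mapsto x$ extends to a map $F:Z\to\Gamma$. Put $\sigma(x,y,t)=F((1-t)\delta_x+t\delta_y)$. The displayed estimate follows from the triangle inequality.

Now put $c_{xy}(k)=\sigma(x,y,t)$ with $t=\min\{1,k/d(x,y)\}$, reading $t=1$ if $x=y$. The steps have length at most $2L$, and $c_{xy}(k)=y$ for $k\ge d(x,y)$. If $t'$ is the corresponding parameter for $x',y'$, then $|t-t'|\,d(x',y')\le2|d(x,y)-d(x',y')|$. So these sequences form a synchronous bicombing.
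\end{proof}

\subsection{Quadratic isoperimetric inequality}

We recover the theorem of Bridson-Groves \cite{BrG}. See also Macura \cite{Mac00} for polynomially growing automorphisms.

\begin{theorem}\label{quad}
Every free-by-cyclic group satisfies a quadratic isoperimetric inequality.
\end{theorem}

\begin{proof}
Let $x_0,x_1,\dots,x_n=x_0$ be a loop in the Cayley graph. Arrange the points $c_{x_0x_i}(k)$, for $0\le i,k\le n$, in a square grid. Three sides of the grid are constant and the fourth is the given loop. Adjacent points of the grid are at bounded distance. So the loop is filled by $n^2$ loops of bounded length.
\end{proof}

\subsection{Conjugator length}

\begin{theorem}\label{conj}
For every free-by-cyclic group $\Gamma$ there is a constant $C$ such that any two conjugate elements $u,u'\in\Gamma$ are conjugate by an element of length at most $C(|u|+|u'|)$. The conjugacy problem in $\Gamma$ can be solved in polynomial time.
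\end{theorem}

\begin{proof}
If the peripheral subgroups of a relatively hyperbolic group have a linear bound on conjugator length, then so does the group \cite{AS}. If they have conjugacy problem solvable in polynomial time, then so does the group \cite{Bu}. By Theorem \ref{relhyp} we may therefore assume that $\Gamma$ is a polynomial mapping torus.

We induct on the rank. Rank $0$ is trivial, so let $T$ be as in Lemma \ref{split}. Suppose that $gug^{-1}=u'$, and put $n=|u|+|u'|$.

\textbf{Case 1: } The elements $u,u'$ act hyperbolically on $T$.

The segment $[o,uo]$ contains a fundamental domain for the axis of $u$, and similarly for $u'$. Choose an edge $e$ of the axis of $u$ in $[o,uo]$. After multiplying $g$ on the left by a power of $u'$, the edge $ge$ lies in $[o,u'o]$. Put $\ell=\ell_e$.

By Lemma \ref{sep}(1), both $\ell$ and $g\ell$ pass within $\lesssim n$ of the identity. By \eqref{line}, the points $x=\ell(0)$ and $x'=(g\ell)(0)=g\cdot\ell(-h(g))$ have length $\lesssim n$. Hence
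\begin{equation}\label{height}
|g|\le|x'|+|\ell(-h(g))|\lesssim n+|h(g)|.
\end{equation}

Consider the edge lines $\ell$ and $u\ell$, and put $D=D_{\ell,u\ell}$. Since $|h(u)|\lesssim n$, we have $D(s)\lesssim d(\ell(s),u\cdot\ell(s))+n$. The distance on the right equals $d(x,ux)$ for $s=0$, and equals $d(x',u'x')$ for $s=-h(g)$. So $D(0)+D(-h(g))\lesssim n$.

Now apply Proposition \ref{div}. If $\ell$ and $u\ell$ are divergent, then $|h(g)|\lesssim n$. If they are parallel, then $a_\ell=a_{u\ell}=ua_\ell u^{-1}$. In that case multiplying $g$ on the right by a power of $a_\ell$ changes neither $gug^{-1}$ nor $g\ell$, and we can arrange that $|h(g)|<m$. In both cases $|g|\lesssim n$ by \eqref{height}. Taking $m$ divisible enough that $a_\ell\in\Gamma_e$, we still have $ge\subset[o,u'o]$.

\textbf{Case 2: } The elements $u,u'$ are elliptic.

The midpoint $v$ of $[o,uo]$ is a vertex fixed by $u$. Either $v=o$, or Lemma \ref{sep}(1) applies to an edge of $[o,uo]$ at $v$. In both cases $X_v$ contains an element of length $\lesssim n$. Conjugate $u$ by its inverse, and treat $u'$ in the same way. So we may assume that $u\in\Gamma_v$ and $u'\in\Gamma_{v'}$ with $v,v'$ standard. Their lengths in these groups are $\lesssim n$, by Lemma \ref{sep}(2).

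Choose one edge in each orbit of oriented edges, starting at a standard vertex. The stabilizer of a chosen edge $e$ contains at most one element $u_e$ of height $h(u)$, and $|u_e|\lesssim n$. Form a graph whose nodes are $u$, $u'$ and the elements $u_e$ which exist, one node for each such $e$. These nodes are placed at $v$, at $v'$ and at the initial vertex of $e$ respectively. Join two nodes if they are placed at the same vertex and are conjugate in its stabilizer. Also join $u_e$ to $u_{e'}$ if $e'$ lies in the orbit of $\bar e$.

Nodes joined in the first way have a conjugator of length $\lesssim n$, by induction. Nodes joined in the second way are conjugate by a fixed element taking $\bar e$ to $e'$. The element $u$ fixes the segment $[v,g^{-1}v']$. Translating the successive vertices of this segment to standard vertices gives a path from $u$ to $u'$ in our graph. The number of nodes is bounded, so there is such a path of bounded length. It gives a conjugator of length $\lesssim n$.

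\textbf{The algorithm: } The word problem in $\Gamma$ is solvable in polynomial time \cite{Sch}. An element lies in a given edge group exactly when it equals the element of that group with the same height, so this too can be tested in polynomial time. Hence a word of length $n$ can be cyclically reduced in the graph of groups in polynomial time. Indeed there are $\lesssim n$ reductions, and each inserts an edge group element whose height is that of a cyclic subword of the input. This tells us whether $u$ and $u'$ are elliptic, and if so it conjugates them into standard vertex groups. If exactly one is elliptic, they are not conjugate.

If both are elliptic, they are conjugate exactly when they are connected in the graph of Case 2. We can build that graph with a bounded number of conjugacy tests in groups of smaller rank.

If both are hyperbolic, note that each edge of $[o,uo]$ has the form $y e_0$, where $y$ is a prefix of the word $u$ and $e_0$ lies in a fixed finite set of edges. The same holds for $u'$. By Case 1, if $u$ and $u'$ are conjugate then there is a conjugator $y'ky^{-1}$, where $y,y'$ are prefixes of $u,u'$, the element $k$ takes one edge of the finite set to another, and $|h(k)|\lesssim n$. The elements $k$ lie in finitely many cosets of cyclic edge groups. So there are $\lesssim n^3$ candidates, each of length $\lesssim n$, and we test them all.
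\end{proof}

\end{document}
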